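\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}
\def\eps{\epsilon}
\def\IIC{\mathsf{IIC}}
\def\Flow{\mathsf{Flow}}
\def\Cov{\mathrm{Cov}}
\def\mg{\mathsf{m}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\Cl{\mathcal{C}}

\title{Exceptional times of dynamical percolation under hyperscaling, and a converse to the BK inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

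\begin{abstract}
We show that critical dynamical bond percolation on $\Z^d$ has exceptional times, of positive Hausdorff dimension, in every dimension in which two standard static postulates hold: annulus crossing probabilities are bounded away from one, and connection probabilities are quasi-multiplicative. Both are expected exactly when $d<6$. The exceptional set then carries a local time, under which the configuration is the Incipient Infinite Cluster. Planarity is replaced by an unconditional inequality, valid on every finite graph: two vertices cannot be much more likely to be joined through a pivotal edge than to be disconnected.
\end{abstract}

\tableofcontents

\section{Introduction}

In {\bf dynamical percolation} on $\Z^d$, each edge has a rate one Poisson clock, and at each ring it is declared open with probability $p$, independently of the past. We take $p=p_c(\Z^d)$ and write $\omega_t$ for the stationary process. At a fixed time there is almost surely no infinite cluster; in intermediate dimensions this was settled only recently (see \cite{KN,WY} and the account in \cite{Feng}). A time is {\bf exceptional} if the cluster of the origin is nevertheless infinite. The set of these times is denoted by $\cE$.

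The basic problem of the subject, going back to H\"aggstr\"om, Peres and Steif \cite{HaPeSt}, is to decide for which $d$ the set $\cE$ is non-empty. Their argument shows that it is empty when $\theta(p_c+\eps)=O(\eps)$, which is known for $d\ge11$ \cite{FvdH}. In the plane, exceptional times were found by Schramm and Steif \cite{SchSt} on the triangular lattice, and by Garban, Pete and Schramm \cite{GPS} on $\Z^2$. Another approach is due to Tassion and Vanneuville \cite{TV}. Hammond, Pete and Schramm \cite{HPS} then built a local time on $\cE$, and showed that it selects Kesten's {\bf Incipient Infinite Cluster} \cite{KestenIIC}.

One expects $\theta(p_c+\eps)\approx\eps^\beta$ with $\beta<1$ for all $d<6$, and hence exceptional times in all these dimensions. The proofs just cited do not extend, even if one grants the usual static estimates on connection probabilities. They rest on planar duality, which supplies exploration interfaces and the separation of alternating arms.

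\subsection{Exceptional times without planarity}

Let $B_r=[-r,r]^d\cap\Z^d$, let $S_r$ be its boundary, and let $A_{r,R}$ be the subgraph induced by $\{r\le|x|\le R\}$, where $|\cdot|$ is the sup norm. Write $\P_H$ for critical percolation on a subgraph $H$, and set
$$\alpha(r,R)=\P(S_r\lra S_R),\qquad \alpha(R)=\alpha(0,R).$$

\begin{definition}
We say that $\Z^d$ satisfies the {\bf hyperscaling postulates} if there is $\varkappa>0$ such that the following hold for all $r\ge1$.
\begin{itemize}
\item[{\bf (BC)}] {\rm Bounded crossing:} $\alpha(r,2r)\le1-\varkappa$.
\item[{\bf (QM)}] {\rm Quasi-multiplicativity:} for every finite subgraph $H\supseteq A_{r,4r}$ and all sets $X\subseteq B_r$ and $Y\subseteq\Z^d\setminus B_{4r}$,
$$\P_H(X\lra Y)\ge\varkappa\,\P_H(X\lra S_{2r})\,\P_H(Y\lra S_{2r}).$$
\end{itemize}
\end{definition}

The first is the annulus form of the postulate of Borgs, Chayes, Kesten and Spencer \cite{BCKS}. The second is the condition under which Basu and Sapozhnikov \cite{BaSa} construct the Incipient Infinite Cluster; they state it for graph-metric balls and induced subgraphs. Both involve only ordinary connection probabilities at $p_c$, and both are conjectured to hold precisely when $d<6$.

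\begin{theorem}\label{t.main}
Let $d\ge2$ and suppose that $\Z^d$ satisfies the hyperscaling postulates. Then, almost surely, $\cE$ is non-empty and has positive Hausdorff dimension.
\end{theorem}

{\bf We do not prove the postulates.} For $d=4,5$, Theorem~\ref{t.main} is therefore conditional: it reduces the dynamical problem to these two static conjectures. For $d=3$, Guo, Li and Zeng \cite{GLZ} derive (BC) and the quasi-multiplicativity of $\alpha$ from an estimate in a paper in preparation, and they sketch the extension to arbitrary sets. For $d=2$ the postulates follow from RSW theory, and we get a new proof of the existence theorem of \cite{GPS}. Nothing is assumed about pivotal edges, near-critical percolation or critical exponents. In particular, $\beta<1$ is not an input.

The picture of \cite{HPS} extends as well. Let $\IIC$ be any weak limit point of $\P(\,\cdot\mid0\lra S_R)$ as $R\to\infty$. Let $M_n$ be its density with respect to $\P$ on the sigma-algebra $\cF_n$ generated by the edges of $B_n$.

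\begin{theorem}[Local time]\label{t.local}
Under the hyperscaling postulates, the measures $M_n(\omega_t)\,dt$ converge almost surely to a non-atomic measure $\mu$ carried by $\cE$. For every function $\phi$ of finitely many edges, almost surely,
$$\lim_{T\to\infty}\frac1{\mu[0,T]}\int_0^T\phi(\omega_t)\,\mu(dt)=\E\int_0^1\phi(\omega_t)\,\mu(dt)=\IIC(\phi).$$
\end{theorem}

Both theorems follow from a decorrelation estimate.

\begin{theorem}[Decorrelation]\label{t.corr}
Under the hyperscaling postulates, there are $\gamma\in(0,1)$ and $C<\infty$ such that $\E\big(M_n(\omega_0)M_n(\omega_t)\big)\le Ct^{-\gamma}$ for all $n$ and all $t\in(0,1]$.
\end{theorem}

Our exponent is not expected to be optimal.

\begin{question}
Under the hyperscaling postulates, is the dimension of $\cE$ equal to $1-\beta$?
\end{question}

\subsection{A converse to the BK inequality}

For a general Boolean function, having pivotal bits does not make the function easy to change by noise, since the damage done at a pivotal may be repaired elsewhere. The next theorem is our means of ruling this out for connection events.

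Consider $\mathsf{Bernoulli}(p)$ bond percolation, $0<p<1$, on a finite multigraph with $m\ge1$ edges. For distinct vertices $a,b$, let $\Flow$ be the maximal number of edge-disjoint open paths from $a$ to $b$, and let $q=\P(a\nlra b)$. By Menger's theorem, $\Flow=1$ exactly when there is an open pivotal edge. The BK inequality \cite{BK} says that $\P(\Flow=1)\ge q(1-q)$. This is always nearly sharp.

\begin{theorem}\label{t.rbk}
On every finite multigraph,
$$\P(\Flow=1)\le\frac{8}{1-p}\,\exp\Big(4\sqrt{\log(m/q)}\Big)\,q .$$
Moreover, $\P(\Flow\le j)\le C(p,j,n)\,m^{1/n}q^{1-1/n}$ for all integers $j,n\ge1$.
\end{theorem}

Some loss is unavoidable. At $p=1/2$, put $\lfloor2^k/k\rfloor$ bundles of $k$ parallel edges in series: then $q\asymp1/k$, while $\P(\Flow=1)\asymp1$.

\subsection{Structure of the paper}

The remainder of the Introduction fixes notation and records two elementary lemmas. Section~\ref{s.local} deduces Theorems~\ref{t.main} and~\ref{t.local} from Theorem~\ref{t.corr}. Section~\ref{s.decor} reduces Theorem~\ref{t.corr} to three static statements. Section~\ref{s.rbk}, which can be read on its own, proves Theorem~\ref{t.rbk}. The static statements are proved in Sections~\ref{s.strict} and~\ref{s.cut}.

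\subsection{Notation and percolation background}

The postulates are in force everywhere except in Section~\ref{s.rbk}. Constants $c,C$ may change from line to line, and we omit integer parts. We write $B_r(x)$ and $S_r(x)$ for translates. The Harris and BK inequalities \cite{Grimmett} are used freely. By exhaustion, (QM) also holds for infinite $H$. Let $\alpha_2(r,R)$ be the probability of {\bf two edge-disjoint open paths} from $S_r$ to $S_R$, and let $\alpha_2(R)=\alpha_2(0,R)$.

\begin{lemma}\label{l.basic}\
\begin{itemize}
\item[{\bf (i)}] $c\,(r/R)^{(d-1)/2}\le\alpha(r,R)\le C(r/R)^c$ for $1\le r\le R$.
\item[{\bf (ii)}] $\alpha(r_1,r_3)\asymp\alpha(r_1,r_2)\,\alpha(r_2,r_3)$ for $0\le r_1\le r_2\le r_3$.
\item[{\bf (iii)}] {\rm (Sealing)} For $u\ge1$, with probability at least $c(K)>0$ the box $B_{Ku}$ contains no open path of diameter at least $u$.
\item[{\bf (iv)}] {\rm (Steering)} Let $|x_i-x_{i-1}|\le u$ for $1\le i\le k$. If the boxes $B_{4u}(x_i)$, $0\le i\le k$, are contained in $H$ and disjoint from $Y$, then
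$$\P_H\big(Y\lra B_{2u}(x_k)\big)\ge c^k\,\P_H\big(Y\lra B_{2u}(x_0)\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The upper bound is (BC) applied in disjoint annuli. At $p_c$, in every dimension, $\alpha(R,3R)\ge c$ \cite[Chapter 5]{KestenBook}. A crossing of $A_{R,3R}$ visits one of $C(R/r)^{d-1}$ boxes of radius $r$ covering $S_{2R}$. By BK, $c\le C(R/r)^{d-1}\alpha(r,R)^2$.

(ii) The upper bound is independence. With $r=\max(r_1,r_2/2,1)$, (QM) gives $\alpha(r_1,r_3)\ge\varkappa\,\alpha(r_1,2r)\,\alpha(2r,\max(r_3,5r))$. By (i), these two factors are at least $c\,\alpha(r_1,r_2)$ and $c\,\alpha(r_2,r_3)$.

(iii) Cover $B_{Ku}$ by boxes of radius $u/4$, and use (BC) and Harris.

(iv) Apply (QM) around $x_i$ with $X=B_u(x_i)\subseteq B_{2u}(x_{i+1})$, and iterate.
\end{proof}

A {\bf ghost field} $\cG$ of intensity $h$ contains each vertex with probability $1-e^{-h}$, independently of everything else. Writing $\Cl_0$ for the cluster of the origin, put
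$$f_h=\P(0\lra\cG\mid\omega)=1-e^{-h|\Cl_0|},\qquad\mg_h=\E f_h,\qquad h_r=\frac1{r^d\alpha(r)}.$$
Aizenman and Barsky \cite{AB} proved that $\mg_h\ge c\sqrt h$ for $h\le1$. We will also need
\begin{equation}\label{e.ghost}
\mg_{h_r}\le C\alpha(r),\qquad\text{and}\qquad\P(B_\ell\lra\cG)\le\frac{C\,\mg_h}{\alpha(\ell)}\quad\text{if }h\le\ell^{-2d}.
\end{equation}
For the first bound, $\P(0\lra x)\le C\alpha(|x|)^2$, so $\E|\Cl_0\cap B_r|\le Cr^d\alpha(r)^2$ by Lemma~\ref{l.basic}(i)--(ii). Now use $\mg_h\le\alpha(r)+h\,\E|\Cl_0\cap B_r|$. For the second, (QM) with $X=\{0\}$ and $Y=\cG\setminus B_{4\ell}$ bounds the probability by $h|B_{4\ell}|+\mg_h/(\varkappa\alpha(2\ell))$, and $h\ell^d\le\sqrt h\le C\mg_h$.

\subsection{The Fourier spectrum and revealment of blocks}

Given $t>0$, {\bf mark} each edge independently with probability $s=1-e^{-t}$. Let $\cR$ be the sigma-algebra generated by the marks and the states of the unmarked edges. Taking the marked edges to be those that ring during $[0,t]$, we see that $\omega_0$ and $\omega_t$ are conditionally i.i.d.\ given $\cR$. Thus, in the usual orthonormal Fourier basis $\{\chi_S\}$ indexed by finite sets of edges,
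\begin{equation}\label{e.fourier}
\E\big(f(\omega_0)f(\omega_t)\big)=\E\big(\E(f\mid\cR)^2\big)=\sum_S\widehat f(S)^2e^{-t|S|}.
\end{equation}
If the edges are partitioned into {\bf blocks}, write $\|S\|$ for the number of blocks that $S$ meets. The following is the revealment theorem of \cite{SchSt}. We repeat their proof, since we need it for blocks.

\begin{lemma}\label{l.SS}
Suppose that a randomized algorithm on a finite set of edges queries blocks one at a time and outputs $O\in\{0,1\}$. Let $f=\E(O\mid\omega)$, and let $\mathcal K$ be a family of blocks, each queried with probability at most $\delta$. Then, for $k\ge1$,
$$\sum_{S\subseteq\bigcup\mathcal K,\ \|S\|=k}\widehat f(S)^2\le k\,\delta\,\E f.$$
\end{lemma}

\begin{proof}
Let $g=\sum\widehat f(S)\chi_S$, summed over these $S$. Let $\mathcal J$ be the information available when the algorithm stops, including its own randomness. Then $\|g\|_2^2=\E\big(O\,\E(g\mid\mathcal J)\big)\le(\E f)^{1/2}\|\E(g\mid\mathcal J)\|_2$.

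Given $\mathcal J$, regard $g$ as a function of the unqueried blocks. If $\|S\|=k$ and $S$ avoids the queried blocks, the coefficient of this function at $S$ is still $\widehat g(S)$. By Parseval,
$$\|\E(g\mid\mathcal J)\|_2^2\le\|g\|_2^2-\sum_S\widehat g(S)^2\,\P(S\text{ avoids the queried blocks})\le k\delta\|g\|_2^2.$$
Combining the two inequalities proves the lemma.
\end{proof}

\section{Construction of the local time}\label{s.local}

This section follows the martingale construction of \cite{HPS}.

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.local}, assuming Theorem~\ref{t.corr}]
The sequence $M_n$ is a mean one martingale, and $M_n=0$ unless $0\lra S_n$. Let $\mu_n(dt)=M_n(\omega_t)\,dt$. For a bounded interval $I$, the sequence $\mu_n(I)$ is a martingale for the filtration generated by the trajectories of the edges of $B_n$. It is bounded in $L^2$ by Theorem~\ref{t.corr}. Using rational intervals, we get an almost sure vague limit $\mu$. By lower semicontinuity and Fatou's lemma, for $0<\zeta<1-\gamma$ and any open unit interval $I$,
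\begin{equation}\label{e.energy}
\E\iint_{I^2}\frac{\mu(dt)\,\mu(dt')}{|t-t'|^\zeta}\le C\iint_{I^2}\frac{dt\,dt'}{|t-t'|^{\zeta+\gamma}}<\infty.
\end{equation}
So $\mu$ has no atoms, and $\E\mu[0,1]=1$.

A point of the support of $\mu$ lies, for every $n$, in the closure of the set of times at which $0\lra S_n$. Unless it is one of the countably many times at which a clock rings, it is exceptional. Hence $\mu$ is carried by $\cE$. The process $\omega_t$ is a product of mixing chains, so it is ergodic and $\mu[0,T]/T\to1$. In particular $\mu\ne0$ almost surely. Frostman's criterion and \eqref{e.energy} now give $\dim_H\cE\ge1-\gamma$.

Finally, $\E\int_0^1\phi(\omega_t)\,\mu_n(dt)=\IIC(\phi)$ for large $n$. The integrand is piecewise constant, $\mu$ has no atoms, and the integrals are bounded in $L^2$, so the identity passes to the limit. The almost sure statement is the ergodic theorem.
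\end{proof}

\section{Decorrelation}\label{s.decor}

\subsection{The skeleton of the argument}

Suppose that time $t$ suffices to decorrelate all scales above $\ell$. The correlation in Theorem~\ref{t.corr} is then about $1/\alpha(\ell)$. So we have to show that a time polynomially shorter than $\alpha(\ell)$ suffices. This polynomial gain comes from the first of our static statements.

\begin{proposition}[Strict BK inequality]\label{p.strict}
There is $\sigma>0$ with $\alpha_2(r)\le Cr^{-2\sigma}\alpha(r)^2$ for all $r\ge1$.
\end{proposition}

Fix such a $\sigma$, and any $\tau\in(0,\sigma)$. We will deduce that a crossing at scale $\ell$ that has one pivotal edge usually has many more than $\ell^\tau/\alpha(\ell)$ of them. Theorem~\ref{t.rbk} converts this into the following.

\begin{proposition}[Cutting off a box]\label{p.cut}
Let $\eps>0$ and $A<\infty$. If $\ell$ is large enough and $s\ge\ell^{-\tau}\alpha(\ell)$, then, with probability at least $1-\ell^{-A}$,
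$$\P\big(S_\ell\nlra S_{\ell^{1+\eps}}\bigm|\cR\big)\ge\ell^{-\eps}.$$
\end{proposition}

This says only that the noise has a small chance of disconnecting a box. However, it forces the sets $S$ that matter in \eqref{e.fourier} to meet very few boxes of size $\ell$. Lemma~\ref{l.SS} is essentially sharp for such sets. We will run this argument for $f_h$, and return to one-arm events by the third static statement.

\begin{lemma}[Long arms meet ghosts]\label{l.ghost}
If $\cG$ has intensity $h_r$ and $R\ge r$, then
$$\P\big(0\lra S_R,\ 0\nlra\cG\text{ in }B_{2R}\big)\le Ce^{-cR/r}.$$
\end{lemma}

For the rest of this section we assume these three statements.

\subsection{Few blocks are relevant}

Some ingredients below have precedents. Exploring from a ghost field to obtain small revealment appears in \cite{Hut}. Combining a variance bound with revealment to control a quenched probability appears in \cite{AGMT}. The entropy step is the usual proof of the level-one inequality \cite{IMR}.

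\begin{proposition}\label{p.mag}
Let $\eps>0$ and $A<\infty$. If $\ell$ is large enough, $1-e^{-t}\ge\ell^{-\tau}\alpha(\ell)$ and $\ell^{-A}\le h\le\ell^{-2d}$, then
$$N:=\E\big(f_h(\omega_0)f_h(\omega_t)\big)\le\ell^\eps\,\mg_h^2/\alpha(\ell).$$
\end{proposition}

\begin{proof}
Write $f=f_h$. Partition the edges into blocks indexed by $x\in\ell\Z^d$, with block $x$ contained in $B_\ell(x)$. Let $f^x\le f$ be the value of $f$ after closing block $x$, and put $F=\E(f\mid\cR)$ and $F^x=\E(f^x\mid\cR)$. The functions $f$ and $f-f^x$ have the same Fourier coefficients at sets meeting block $x$. So \eqref{e.fourier} gives
\begin{equation}\label{e.ES}
\sum_S\|S\|\,\widehat f(S)^2e^{-t|S|}\le\sum_x\E(F-F^x)^2.
\end{equation}
Let $L=\ell^{1+\eps}$ and $D_x=\{S_\ell(x)\nlra S_L(x)\}$. Call $x$ {\bf good} if $\P(D_x\mid\cR)\ge\ell^{-\eps}$.

Condition on $\cR$. Let $Q$ be the resulting product measure, and let $\nu=(f/F)\,Q$. Since $h/2\le f\le1$, the relative entropy of $\nu$ with respect to $Q$ is at most $\log(2/h)$. If $|x|>L$, then on $D_x$ the cluster of the origin avoids $B_\ell(x)$, so $f=f^x$. By Harris,
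$$\nu(D_x)=\frac{Q(f^x\1_{D_x})}{F}\le Q(D_x)(1-y_x),\qquad\text{where }y_x=\frac{F-F^x}{F}.$$
The relative entropy between the laws of $\1_{D_x}$ under $\nu$ and $Q$ is therefore at least $Q(D_x)y_x^2/2$.

Split the indices into $C\ell^{d\eps}$ classes, in each of which the boxes $B_L(x)$ are disjoint. Within a class the events $D_x$ are $Q$-independent, so these relative entropies sum to at most $\log(2/h)$. There are at most $C\ell^{d\eps}$ indices with $|x|\le L$, and for them we use $y_x\le1$. Altogether, for large $\ell$,
\begin{equation}\label{e.good}
\sum_{x\text{ good}}(F-F^x)^2\le\ell^{(d+2)\eps}F^2.
\end{equation}

Next, $f\ne f^x$ requires the cluster of the origin to reach $B_\ell(x)$ without using block $x$. Hence $f-f^x\le e^{-h(|x|-\ell)}$. By Proposition~\ref{p.cut}, for any fixed $A'$ the indices that are not good contribute to \eqref{e.ES} at most
$$\sum_x\min\big(\ell^{-A'},e^{-h(|x|-\ell)}\big).$$
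If $A'$ is large in terms of $A$, this is at most $h^2/4\le\mg_h^2\le N$. Since $\E F^2=N$, the left side of \eqref{e.ES} is at most $2\ell^{(d+2)\eps}N$. So sets with $\|S\|\le k:=4\ell^{(d+2)\eps}$ account for at least half of $N$.

Apply Lemma~\ref{l.SS} to the algorithm that samples $\cG$, explores the clusters of all ghosts block by block, and outputs $\1\{0\lra\cG\}$. (Do this in a finite box and let the box grow; the Fourier coefficients converge.) Each block is queried with probability at most $\P(B_\ell\lra\cG)$. By \eqref{e.ghost},
$$N\le2\sum_{\|S\|\le k}\widehat f(S)^2\le Ck^2\,\mg_h^2/\alpha(\ell).$$
Since $\eps$ was arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.corr}]
By \eqref{e.fourier}, the correlation decreases in $t$ and increases in $n$. So we may take $t$ small and $n$ large. Let $\ell$ be minimal with $\ell^{-\tau}\alpha(\ell)\le1-e^{-t}$. Then $t\asymp\ell^{-\tau}\alpha(\ell)\ge c\,\ell^{-d-\tau}$. By Lemma~\ref{l.basic}(i), there is a constant $A\ge9$ such that $r=\ell^A$ satisfies $\alpha(r)\le t^2$.

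For $\eps\in(0,1/2)$, take $h=h_{r^{1-\eps}}$. Then $r^{-d}\le h\le\ell^{-2d}$, and $\mg_h\le Cr^{d\eps}\alpha(r)$ by \eqref{e.ghost}. Lemma~\ref{l.ghost} gives $\E\big(\1\{0\lra S_r\}(1-f_h)\big)\le Ce^{-cr^\eps}$. Hence, by Proposition~\ref{p.mag},
\begin{equation}\label{e.inner}
\P(0\lra S_r\text{ in both }\omega_0\text{ and }\omega_t)\le C\ell^{(1+2dA)\eps}\,\alpha(r)^2/\alpha(\ell).
\end{equation}

For the scales beyond $r$, a crude bound is enough. Let $n\ge r$ and $R\ge2n$, and put $g=\P(S_r\lra S_R\mid\cF_n)$. Exploring from $S_R$ queries each edge of $B_n$ with probability at most $2\alpha(R/2)$. Lemma~\ref{l.SS}, with single edges as blocks, gives
$$\E\big(g(\omega_0)g(\omega_t)\big)\le\alpha(r,R)^2+C\alpha(R)\alpha(r,R)\sum_{k\ge1}ke^{-kt}\le C\,\frac{\alpha(R)^2}{\alpha(r)^2},$$
where we used $\alpha(r)\le t^2$. Now $\P(0\lra S_R\mid\cF_n)\le\1\{0\lra S_r\}\,g$, and the two factors depend on disjoint sets of edges. Multiply the last bound by \eqref{e.inner}, divide by $\alpha(R)^2$, and let $R\to\infty$ along the sequence defining $\IIC$. For small $\eps$ we obtain
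$$\E\big(M_n(\omega_0)M_n(\omega_t)\big)\le\frac{C\ell^{\tau/2}}{\alpha(\ell)}\le\frac{C\ell^{-\tau/2}}{t}\le C\,t^{-1+\tau/(2d+2\tau)}.\qedhere$$
\end{proof}

\section{Contacts, and the converse to the BK inequality}\label{s.rbk}

We work in the setting of Theorem~\ref{t.rbk}, and identify a configuration with its set of open edges.

\begin{definition}
Suppose that $a\nlra b$. An edge $uv$ is a {\bf contact} if $a\lra u$, and either $v=b$ or there are two edge-disjoint open paths from $v$ to $b$. Let $Z$ be the number of contacts, with $Z=0$ when $a\lra b$.
\end{definition}

Equivalently, $e$ is a contact of $\omega$ if it is the last pivotal edge on the way from $a$ to $b$ in $\omega\cup\{e\}$. It follows that
\begin{equation}\label{e.first}
\P(\Flow=1)=\tfrac p{1-p}\,\E Z.
\end{equation}

\begin{proposition}[Contacts are few]\label{p.contact}
For every $n\ge1$, we have $\E Z^n\le m\,p^{-n}8^{n^2}$.
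\end{proposition}

\begin{proof}
If we open one contact, we can recognize it afterwards as the last pivotal. We will use a randomized depth-first search to recognize $n$ opened contacts at once.

Discard loops. As in \cite{KN,Feng}, replace each vertex other than $b$ by a path of permanently open edges, and attach the original edges to distinct vertices of this path. Take as the root an end of the path that replaces $a$. Now the root has degree at most two, and all vertices other than $b$ have degree at most three.

Let $a\nlra b$. Run a depth-first search of the open cluster $\Cl$ of the root. On first reaching a vertex, the search has at most two further edges to examine, and a fair coin at that vertex decides their order. Let $\cT$ be the search tree, regarded as an unordered rooted tree, with each contact added as a pendant edge at its endpoint in $\Cl$.

Suppose that $x$ has two children in $\cT$. If one of them is a contact, that edge is closed and the order at $x$ is immaterial. Otherwise, when the search first reaches $x$, the two children lie in different open components of the set of unvisited vertices, and these components are searched separately. Either way, reversing the coin at $x$ does not change $\cT$. Therefore, {\em given $\omega$ and $\cT$, the coins at vertices with two children are independent and fair.}

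Assume that $Z\ge2^n$. Descend $\cT$ from the root, always choosing a child that carries at least half of the remaining contacts, with a deterministic rule for ties. This gives a path $P$ in $\Cl$ followed by a contact $e_0$. Every other contact branches off at some vertex of $P$. Call a set $E$ of $n$ contacts other than $e_0$ a {\bf comb} if their branching vertices are distinct.

Deleting the branches at any $i$ vertices of $P$ leaves at least $2^{-i}Z$ contacts, counting $e_0$. This follows by induction up the path, since each branch holds at most half of the contacts below its vertex. Choosing the elements of a comb one by one, we see that the number of combs is at least
\begin{equation}\label{e.combs}
\frac1{n!}\prod_{i=0}^{n-1}(2^{-i}Z-1)\ge\frac{2^{-n(n+1)/2}}{n!}\,Z^n\ge2^{-n^2}Z^n.
\end{equation}
(The abundance of such caterpillars in binary trees is known; see \cite{CSW}.) Call a comb {\bf late} if, at each of its branching vertices, the search heads towards $e_0$ first. Given $\omega$ and $\cT$, each comb is late with probability $2^{-n}$.

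We claim that {\em a late comb $E$ is determined by $\omega\cup E$, the coins, and $e_0$.} Run the search in $\omega\cup E$ until it examines $e_0$. It agrees with the search in $\omega$, since no edge of $E$ has been examined yet. This recovers $P$.

In a depth-first search, every open edge of $\Cl$ joins a vertex to one of its ancestors. So the components of $\Cl\setminus P$ are the subtrees hanging off $P$, and at most one edge of $E$ leaves each of them. For $w\in P$, consider the paths in $\omega\cup E$ from $w$ to $b$ that meet $P$ only at $w$. Apart from the closed edge $e_0$, the vertex $w$ has at most one edge leading off $P$. So, if such paths exist, they all begin with the same edge, and they all leave $\Cl$ for the first time through the same $e\in E$. Since $e$ is a contact, it is the last original edge common to all these paths. Every $e\in E$ is found in this way from its branching vertex, and the claim follows.

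There are at most $m$ choices for $e_0$, and $\P(\omega)\le p^{-n}\P(\omega\cup E)$. So the expected number of late combs is at most $mp^{-n}$. With \eqref{e.combs}, this gives $\E Z^n\le2^{n^2}+2^{n^2+n}mp^{-n}\le mp^{-n}8^{n^2}$.
\end{proof}

\begin{lemma}\label{l.mincut}
If $\Flow(\omega)=i\ge1$, there is a set $E$ of $i$ open edges such that $a\nlra b$ in $\omega\setminus E$ and every edge of $E$ is a contact of $\omega\setminus E$.
\end{lemma}

\begin{proof}
By Menger's theorem, some set $E$ of $i$ open edges separates $a$ from $b$. Choose it so that the cluster of $a$ in $\omega\setminus E$ is as large as possible. Since $i$ is minimal, each $e=uv\in E$ has $a\lra u$ and $v\lra b$ in $\omega\setminus E$. If an edge $e'$ separated $v$ from $b$ in $\omega\setminus E$, replacing $e$ by $e'$ would give a separating set with a larger cluster of $a$. So $e$ is a contact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rbk}]
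By \eqref{e.first}, H\"older's inequality and Proposition~\ref{p.contact},
$$\P(\Flow=1)\le\tfrac p{1-p}(\E Z^n)^{1/n}q^{1-1/n}\le\tfrac1{1-p}\,8^n(m/q)^{1/n}q.$$
Take $n=\lceil\sqrt{\log(m/q)}\,\rceil$. For $1\le i\le j$, Lemma~\ref{l.mincut} gives
$$\P(\Flow=i)\le\big(\tfrac p{1-p}\big)^i\,\E Z^i\le\big(\tfrac p{1-p}\big)^i(\E Z^{in})^{1/n}q^{1-1/n},$$
and the second statement follows from Proposition~\ref{p.contact}.
\end{proof}

\section{Two disjoint arms are rarer than two independent arms}\label{s.strict}

Here we prove Proposition~\ref{p.strict}. For strict inequalities between planar arm exponents, see \cite{RT}. We follow the original proof of the BK inequality \cite{BK}, which splits edges into two independent copies, and show that it loses a definite amount at every scale. The loss comes from two sealed tubes, either of which can serve either arm.

\subsection{Choosing the tubes}

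Let $\pi(w,\lambda)$ be the probability that $[0,\lambda]\times[-w,w]^{d-1}$ is crossed lengthwise by an open path.

\begin{lemma}\label{l.tube}
There is $C_0$ such that, for all large $u$, one can find $u\le w<w'\le2u$ and $u\le\lambda\le C_0u$ with
$$w'-w\ge u/C_0,\qquad\pi(w',\lambda)\le\tfrac14,\qquad\pi(w,3\lambda+20u)\ge\max\big(8\pi(w',\lambda)^4,\,1/C_0\big).$$
\end{lemma}

\begin{proof}
For $w\in[u,2u]$ and $\lambda\ge u$ we have $e^{-C\lambda/u}\le\pi(w,\lambda)\le e^{-c\lambda/u}$. The upper bound is sealing. For the lower bound, let $v=u/10$, and let $x$ be a point on the axis at distance $2u$ before the tube. By a union bound, for some $x_0\in S_{6v}(x)$, the box $B_v(x)$ is joined to $B_{2v}(x_0)$ within $B_{6v}(x)$ with probability at least $c$. Steer from $x_0$ along $S_{6v}(x)$ to the axis, and then along the axis beyond the far end of the tube. All this takes place in $\Z\times[-u,u]^{d-1}$.

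Now set $w_k=2u-ku/k_0$, $\lambda_0=Ku$ and $\lambda_{k+1}=3\lambda_k+20u$, with $K$ a large constant. The rates $-(u/\lambda_k)\log\pi(w_k,\lambda_k)$ lie in $[c,C]$. Whenever $\pi(w_{k+1},\lambda_{k+1})<8\pi(w_k,\lambda_k)^4$, the rate grows by a factor of at least $5/4$. If $k_0$ is large, this cannot happen for all $k<k_0$. For a $k$ at which it fails, take $(w,w',\lambda)=(w_{k+1},w_k,\lambda_k)$.
\end{proof}

\subsection{Splitting edges}

\begin{proof}[Proof of Proposition~\ref{p.strict}]
It suffices to find, for each $\eps>0$, a $K$ such that $\alpha_2(r,Kr)\le\eps\,\alpha(r,Kr)^2$ for all large $r$. Indeed, independence and Lemma~\ref{l.basic}(ii) then give $\alpha_2(r,K^nr)\le(C\eps)^n\alpha(r,K^nr)^2$, with $C$ independent of $\eps$.

Work in the graph $A_{r,R}$, where $R=Kr$. For a set $\cS$ of edges, take two configurations, called copies $1$ and $2$, that are independent on $\cS$ and equal elsewhere. A {\bf compatible pair} consists of an open path in each copy, the two paths having no common edge outside $\cS$. Let $Q(\cS)$ be the probability that there is a compatible pair from $S_r$ to $S_R$. Then $Q(\emptyset)=\alpha_2(r,R)$, and $Q=\alpha(r,R)^2$ when all edges are split.

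Moreover, $Q$ increases with $\cS$, even conditionally on the edges whose status is not being changed. For suppose that, given the other edges, the event holds exactly when the unsplit edge $e$ is open. Then $e$ is used by just one of the two paths, so after splitting it is enough that $e$ be open in the corresponding copy.

Suppose that $\alpha_2(r,R)>\eps\,\alpha(r,R)^2$. We will find $\Lambda$ and $c_\eps>0$, independent of $r$ and $K$, such that
\begin{equation}\label{e.gain}
Q(B_{\Lambda a})-Q(B_a)\ge c_\eps\,\alpha(r,R)^2\qquad\text{whenever }4r\le a\le R/\Lambda,
\end{equation}
where a box stands for its set of edges. For large $K$, summing over a geometric sequence of values of $a$ contradicts $Q\le\alpha(r,R)^2$.

\medskip\noindent{\bf Geometry.} Apply Lemma~\ref{l.tube} with $u=a/10$, and put
\begin{gather*}
T^+=[50u,70u+3\lambda]\times[-w,w]^{d-1},\qquad\Sigma^+=[60u,60u+3\lambda]\times[-w',w']^{d-1},\\
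D=A_{60u,\,60u+3\lambda}.
\end{gather*}
Thus the tube $T^+$ passes through the annulus $D$ and protrudes by $10u$ at both ends. Cut the wider tube $\Sigma^+$ into three sections of length $\lambda$. Call the middle one $L^+$, and assign to it the edges in its two end faces. Let $T^-,\Sigma^-,L^-$ be the images of these sets under $x\mapsto-x$. Fix a constant $C_1$ such that everything lies in $B_{b/5}$, where $b=C_1a$.

\medskip\noindent{\bf Step 1: the two ends.} In each copy $i$, reveal the set $X_i$ of vertices joined to $S_r$ in $A_{r,a/2}$. We have $\alpha(r,2a)\ge c\,\alpha(r,a/2)$. So, with probability at least $c\,\alpha(r,a)$, the conditional probability that $X_i\lra S_{2a}$ by unrevealed edges is at least $c$.

For the outer end, split all edges of $B_{\Lambda a}$. Reveal the edges outside $B_{\Lambda a}$ and, in each copy, the clusters of $A_{2b,\Lambda a}$ that meet $S_{\Lambda a}$. Let $\mathsf{Out}$ be the event that
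\begin{itemize}
\item in each copy $i$, exactly one of these clusters, $Y_i$, reaches $S_{2b}$; and
\item the revealed edges contain a compatible pair from $Y_1$ and $Y_2$ to $S_R$.
\end{itemize}
Let $y_i$ be the conditional probability that $Y_i\lra S_{b/2}$ by unrevealed edges, and put $\vartheta=\alpha(2b,\Lambda a)\alpha(\Lambda a,R)$. By BK, $\P(\mathsf{Out})\le\vartheta^2$.

Since $Q(B_{\Lambda a})>\eps\,\alpha(r,R)^2$, Lemma~\ref{l.basic}(ii) shows that a compatible pair from $S_{b/2}$ to $S_R$ exists with probability at least $c\eps\vartheta^2$, with $c$ independent of $\Lambda$. When $Y_i$ is unique, an open path can pass between unrevealed and revealed edges only at $Y_i$. Using BK for the case of a second crossing cluster, we get
$$c\eps\vartheta^2\le2\alpha(2b,\Lambda a)\,\vartheta^2+\E(\1_{\mathsf{Out}}\,y_1y_2).$$
Choose $\Lambda$ so that $2\alpha(2b,\Lambda a)\le c\eps/2$. Then $\P(\mathsf{Out},\ y_1y_2\ge c\eps/4)\ge c\eps\vartheta^2/4$.

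Let $\mathsf{Ends}$ be the intersection of this last event with the two events for $X_1$ and $X_2$. It is independent of the edges of $A_{a,b}$, and
\begin{equation}\label{e.ends}
\P(\mathsf{Ends})\ge c_\eps\,\alpha(r,R)^2.
\end{equation}

\medskip\noindent{\bf Step 2: sealing the tubes.} Let $\cS=B_{\Lambda a}\setminus(L^+\cup L^-)$ and $\cS'=\cS\cup(L^+\cap T^+)$. By monotonicity, it is enough to prove \eqref{e.gain} for $Q(\cS')-Q(\cS)$. We work with $\cS$ split. Write $\xi^\pm$ for the configuration on $L^\pm\cap T^\pm$, and $\eta$ for the configuration on the other edges of $L^+\cup L^-$. These are common to both copies. Let $\mathcal N$ be the event that neither $L^+$ nor $L^-$ is crossed lengthwise, so that $\P(\mathcal N)\ge1/2$.

The following is done in each copy separately. Reveal the edges of $D$ outside $T^+\cup T^-$. Let $\cW$ be the event that they contain no open path of diameter at least $w'-w$, and that $\P(\mathcal N\mid\eta)\ge1/4$. This event is decreasing, and $\P(\cW)\ge c$ by sealing and Harris. On $\cW$, every open crossing of $D$ lies in $\Sigma^+$ or in $\Sigma^-$.

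Next, in each of the four end sections of $\Sigma^\pm$, reveal the clusters of that section that meet the face it shares with $L^\pm$. Let $\mathsf{Uniq}$ be the event that exactly one such cluster crosses each end section. Call it $U^\pm$ in the inner section and $V^\pm$ in the outer one. On $\cW\cap\mathsf{Uniq}$ we define two objects.
\begin{itemize}
\item The weight $g$ is the product, over these four clusters, of the conditional probability that the cluster is joined to the nearer end of its tube $T^\pm$ by unrevealed edges of $T^\pm\setminus L^\pm$.
\item The increasing event $J^\pm$ is the set of $\xi^\pm$ for which $U^\pm\lra V^\pm$ in $\Sigma^\pm$. We write $\P(J^\pm)$ for its probability over $\xi^\pm$ alone.
\end{itemize}
Both are determined by the revealed edges. Off $\cW\cap\mathsf{Uniq}$, set $g=0$.

On $\mathsf{Uniq}$, a lengthwise crossing of $T^\pm$ first meets the revealed clusters in $U^\pm$ and last meets them in $V^\pm$, and it implies $J^\pm$. If both tubes are crossed and $\mathsf{Uniq}$ fails, then in one of $\Sigma^\pm$ all three sections are crossed and an end section is crossed twice disjointly. Write $\pi=\pi(w,3\lambda+20u)$. By BK, Harris and Lemma~\ref{l.tube},
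\begin{equation}\label{e.weight}
\E\big(g\,\P(J^+)\P(J^-)\big)\ge\P(\cW)\big(\pi^2-4\pi\,\pi(w',\lambda)^4\big)\ge c.
\end{equation}

\medskip\noindent{\bf Step 3: the gain from splitting.} We now use subscripts for the copies, and assume $\mathsf{Ends}$. Let $H_i$ be the graph of edges of $\cS$ that are unrevealed in copy $i$. It contains $A_{a,4a}$ and $A_{b/4,b}$.

In $H_i$, steer the connection of $U_i^\pm$ along the axis, from the inner end of $T^\pm$ to the point at distance $18u$ from the origin. It has then reached $S_{2a}$, and (QM) in $A_{a,4a}$ joins it to $X_i$. Likewise, steer $V_i^\pm$ outwards beyond $S_{b/2}$, and join it to $Y_i$ by (QM) in $A_{b/4,b}$. By Harris, with conditional probability at least $c_\eps\,g_1g_2$ we have
\begin{equation}\label{e.attach}
U_i^\pm\lra X_i\quad\text{and}\quad V_i^\pm\lra Y_i\quad\text{in }H_i,\qquad\text{for }i=1,2\text{ and both signs.}
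\end{equation}

Condition on everything except $\xi^\pm$, and suppose that $\mathsf{Ends}$, $g_1g_2>0$ and \eqref{e.attach} hold. By BK, with probability at least $\Cov(J_1^-,J_2^-)$, both $J_1^-$ and $J_2^-$ occur but they do not occur disjointly. Fix such a $\xi^-$. Then $\Sigma^-$ can carry either path of a compatible pair, but not both. So, with $\cS$ split, a compatible pair exists only if $\xi^+\in J_1^+\cup J_2^+$.

With $\cS'$ split, there are two independent copies $\xi_1^+,\xi_2^+$ of $\xi^+$. A compatible pair exists as soon as $\xi_1^+\in J_1^+$ or $\xi_2^+\in J_2^+$, the other path using $\Sigma^-$. So splitting increases the conditional probability by at least $\Cov(J_1^+,J_2^+)$. Under every other conditioning it does not decrease it. Hence
\begin{equation}\label{e.cov}
Q(\cS')-Q(\cS)\ge c_\eps\,\P(\mathsf{Ends})\;\E\big(g_1g_2\,\Cov(J_1^+,J_2^+)\,\Cov(J_1^-,J_2^-)\big).
\end{equation}

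\medskip\noindent{\bf Step 4: the covariances are not small.} Given $\eta$, the data revealed in the two copies in Step 2 are i.i.d. So the last expectation equals $\E\Phi^2$, where
$$\Phi=\E\Big(g\,\big(\1_{J^+}(\xi^+)-\P(J^+)\big)\big(\1_{J^-}(\xi^-)-\P(J^-)\big)\Bigm|\eta,\xi^+,\xi^-\Big).$$
On $\mathcal N$ both indicators vanish, so $\Phi=\varphi(\eta):=\E\big(g\,\P(J^+)\P(J^-)\mid\eta\big)$. By the definition of $\cW$, we have $\varphi=0$ unless $\P(\mathcal N\mid\eta)\ge1/4$. Therefore $\E\Phi^2\ge\frac14(\E\varphi)^2\ge c$, by \eqref{e.weight}. Together with \eqref{e.ends} and \eqref{e.cov}, this proves \eqref{e.gain}.
\end{proof}

\section{Cutting off a box with marked edges}\label{s.cut}

\subsection{Long arms meet ghosts}

We use the path comparison of Feng \cite[Section 2]{Feng}, in the conditional form recorded in \cite[Lemma 2.1]{GLZ}. Consider independent bond percolation on a finite graph, with a vertex $o$ and a vertex set $W\not\ni o$. On the event $o\lra W$ one can choose, using extra randomness, an open walk $\Gamma$ from $o$ to $W$ such that
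\begin{equation}\label{e.feng}
\P(o\nlra T\mid\Gamma=\gamma)\le\P(\gamma\nlra T)^{1/3}
\end{equation}
for every possible value $\gamma$ and every vertex set $T$. On the right, $\gamma$ is a deterministic set of vertices in an unconditioned configuration.

\begin{proof}[Proof of Lemma~\ref{l.ghost}]
We may assume that $R\ge20r$. We may also assume that $r$ is large, since an arm contains at least $R$ vertices.

Let $N$ count the vertices of $B_{5r}\setminus B_{4r}$ that are joined to $S_{2r}$ in $B_{6r}$. By steering with $u=r/10$ and then (QM), each vertex is counted with probability at least $c\,\alpha(r)$. By Lemma~\ref{l.basic}(ii), two vertices $y,y'$ are both counted with probability at most $C\alpha(|y-y'|)\alpha(r)$. So $\E N\ge c/h_r$ and, by Lemma~\ref{l.basic}(i), $\E N^2\le C/h_r^2$. Hence one of these vertices is a ghost with probability at least $c$. By (QM), for every set $\gamma\subseteq B_r$,
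\begin{equation}\label{e.thick}
\P(\gamma\lra\cG\text{ in }B_{6r})\ge c\,\P(\gamma\lra S_{2r}).
\end{equation}

Call a path $\gamma$ in $B_r$ from $B_{r/2}$ to $S_r$ {\bf thin} if $\P(\gamma\lra S_{2r})<\delta$. Let $\mathsf{Thin}$ be the event that some open path from $B_{r/2}$ to $S_{2r}$ is thin up to its first visit to $S_r$. We claim that $\P(\mathsf{Thin})\le C\delta$.

Going through the thin paths in a fixed order, greedily select a maximal family $\mathcal P$ of vertex-disjoint open ones. By (BC) and BK, $\E|\mathcal P|\le C$. Conditioning on $\mathcal P$ opens its paths and imposes a decreasing event on the other edges. On $\mathsf{Thin}$, maximality implies that some path of $\mathcal P$ is joined to $S_{2r}$. By Harris, this has conditional probability at most $\delta|\mathcal P|$, which proves the claim.

The translates of $\mathsf{Thin}$ by $x\in(r/2)\Z^d$ have a bounded range of dependence on this grid. Fix $\delta$ small. By a Peierls argument, outside an event of probability $Ce^{-cR/r}$, every open path from $0$ to $S_R$ visits $B_{r/2}(x)$ for at least $cR/r$ grid points $x\in B_{R/2}$ at which $\mathsf{Thin}$ fails. We may take these points to have disjoint boxes $B_{6r}(x)$. Around each of them the path has a piece that is not thin. By \eqref{e.thick}, every such path $\gamma$ satisfies $\P(\gamma\nlra\cG\text{ in }B_{2R})\le e^{-cR/r}$. Finally, apply \eqref{e.feng} in $B_{2R}$ with $W=S_R$ and $T=\cG\cap B_{2R}$, and average over $\cG$ using Jensen's inequality.
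\end{proof}

\subsection{One pivotal means many pivotals}

The next proof follows a connection from one pivotal to the next, as in Menshikov's argument \cite{Men}. Proposition~\ref{p.strict} enters as follows. In {\em any} subgraph $H$, the probability of two edge-disjoint open paths from $v$ to $S_r(v)$ is at most $\alpha_2(r)$. By BK, it is also at most $\P_H(v\lra S_r(v))^2$. Taking the geometric mean, it is at most
\begin{equation}\label{e.hazard}
Cr^{-\sigma}\alpha(r)\;\P_H\big(v\lra S_r(v)\big).
\end{equation}

\begin{lemma}\label{l.piv}
Let $0<\tau'<\sigma$. There is $c_1\in(0,1)$ such that, for all large $n$ and all $\ell\le n/2$, some $R\in[n,2n]$ satisfies
$$\P\big(B_\ell\lra S_R,\text{ and the number of pivotal edges lies in }[1,k]\big)\le n^{-c_1},\qquad k:=\frac{n^{\tau'}}{\alpha(n)}.$$
\end{lemma}

\begin{proof}
Let $r_1=n^{1-\delta}$, $r_2=n^{1-2\delta'}$ and $r_3=n^{1-\delta'}$. Here $\delta$ is small in terms of $\sigma-\tau'$, and $\delta'$ is small in terms of $\delta$. Contract $B_\ell$ to a vertex $a$, and take a ghost field of intensity $h_{r_2}$. We first list four events of polynomially small probability.

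\medskip
{\bf (1)} {\em The $2$-edge-connected open component of $a$ in the whole lattice has radius in $[R-r_3,R)$.} By averaging, we can choose $R\in[n,2n]$ so that this has probability at most $Cr_3/n$.

\medskip
Now work in $B_R$. For a bridge $e$ of the open cluster of $a$, let $D_e$ be the part that $e$ cuts off from $a$, and let $v_e$ be the endpoint of $e$ in $D_e$. The {\bf depth} of $e$ is the number of bridges separating $v_e$ from $a$. Call $e$ {\bf long} if $D_e$ contains a path from $v_e$ to $S_{r_1}(v_e)$, and a {\bf fork} if it contains two edge-disjoint such paths.

\medskip
{\bf (2)} {\em There is a fork of depth at most $k$.} Condition on $e$ being open and on the cluster of $a$ in $\omega\setminus\{e\}$. This determines whether $e$ is a bridge, and its depth. It leaves $D_e$ distributed as a percolation cluster in the remaining graph. By \eqref{e.hazard}, the expected number of forks of depth $i$ is at most $Cr_1^{-\sigma}\alpha(r_1)$ times the expected number of long bridges of depth $i$. Bridges of equal depth have disjoint sets $D_e$. By (BC) and BK, the maximal number of disjoint open paths of diameter $r_1$ in $B_R$ has mean at most $C(n/r_1)^d$. So the probability of (2) is at most
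$$Ck\,r_1^{-\sigma}\alpha(r_1)(n/r_1)^d\le Cn^{\tau'-\sigma+\delta(2d+\sigma)}.$$

{\bf (3)} {\em Some $x\in B_R$ is joined to $S_{r_3/8}(x)$, but to no ghost within $B_{r_3/4}(x)$.} By Lemma~\ref{l.ghost}, this has probability at most $Cn^de^{-cr_3/r_2}$.

\medskip
{\bf (4)} {\em Some ghost $y\in B_R$ is joined to $S_{r_1}(y)$, and there are two edge-disjoint open paths from $S_{r_1}(y)$ to $S_{r_3/4}(y)$.} By Lemma~\ref{l.basic}, this has probability at most
$$Cn^dh_{r_2}\,\alpha(r_1)\,\alpha(r_1,r_3)^2\le C(n/r_2)^d\alpha(r_1,r_3)\le Cn^{2d\delta'-c(\delta-\delta')}.$$

It remains to show that the event in the lemma implies one of (1)--(4). Suppose that it holds and that (1)--(3) fail. The pivotal edges $e_1,\dots,e_j$ are bridges of depths $1,\dots,j$, where $j\le k$. Write $v_i=v_{e_i}$ and $D_i=D_{e_i}$. The component in (1) does not reach $S_R$, and it is adjacent to $v_1$. So $v_1$ is at distance at least $r_3$ from $S_R$.

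Take an open self-avoiding path $\gamma$ in $D_1$ from $v_1$ to $S_R$. It passes through every $v_i$. Let $x$ be its first vertex at distance $r_3/2$ from $v_1$. Since (3) fails, $x$ is joined within $B_{r_3/4}(x)$ to a ghost $y$. This box misses $v_1$, so $y\in D_1$.

Let $i$ be the last index with $y\in D_i$. No single edge separates $v_i$ from both $y$ and $S_R$ in $D_i$, since it would be a later pivotal with $y$ beyond it. By Menger's theorem, $D_i$ contains edge-disjoint paths from $v_i$ to $y$ and from $v_i$ to $S_R$.

The vertex $v_i$ either precedes $x$ on $\gamma$ or lies on the path from $x$ to $y$. In both cases it is at distance at least $r_3/4$ from $S_R$. Since $e_i$ is not a fork, we conclude that $|y-v_i|<r_1$. So $\gamma$ passes within $r_1$ of $y$, while both of its ends are at distance at least $r_3/4$ from $y$. Thus (4) occurs.
\end{proof}

\subsection{From marked pivotals to marked cutsets}

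\begin{proof}[Proof of Proposition~\ref{p.cut}]
Fix $\tau'\in(\tau,\sigma)$, and let $c_1$ be given by Lemma~\ref{l.piv}. For small $\eps'>0$, put $n=\ell^{1+\eps'}$ and take $R$ from that lemma. Work in $B_R$, with $B_\ell$ contracted to $a$ and $S_R$ contracted to $b$. Since $sk\ge n^{\tau'-\tau}$,
\begin{equation}\label{e.nomark}
\P(\Flow=1,\text{ and no pivotal edge is marked})\le2n^{-c_1}.
\end{equation}
By BK and Lemma~\ref{l.basic}(i), there is $j=j(\eps')$ with $\P(\Flow>j)\le1/n$ for large $\ell$.

Let $\mathsf{Cut}$ be the event that $a$ can be separated from $b$ by closing at most $j$ marked edges. Call a contact $e$ of a configuration {\bf bad} if, after opening $e$, no pivotal edge is marked. Let $Z'\le Z$ count the bad contacts. Since an opened contact is the last pivotal, \eqref{e.nomark} gives $\E Z'\le Cn^{-c_1}$.

Suppose that $1\le\Flow(\omega)\le j$. Take $E$ from Lemma~\ref{l.mincut}, and suppose that no edge of $E$ is bad in $\omega\setminus E$. For each $e=uv\in E$, choose a marked pivotal $e'$ of $(\omega\setminus E)\cup\{e\}$. Then either $e'=e$, or $e'$ separates $a$ from $u$ in $\omega\setminus E$. Every open path from $a$ to $b$ in $\omega$ uses an edge of $E$, and if $e$ is the first one, the path uses $e'$. So $\mathsf{Cut}$ occurs.

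Consequently, if $\Flow\le j$ and $\mathsf{Cut}$ fails, then $\omega$ arises from a disconnected configuration by opening at most $j$ contacts, one of them bad. With $z=n^{c_1/(2j)}$,
$$\P(\mathsf{Cut}^c)\le\frac1n+C\,\E(Z'Z^{j-1})\le\frac1n+Cz^{j}\,\E Z'+C\,\E(Z^j\1_{Z>z})\le Cn^{-c_1/2}.$$
The last step uses Proposition~\ref{p.contact} with a high moment. The constant $C$ depends on $\eps'$, but the exponent does not.

By Markov's inequality, $\P(\mathsf{Cut}\mid\cR)\ge1/2$ outside an event of probability $Cn^{-c_1/2}$. Given such an $\cR$, contract the open unmarked edges and delete the closed ones. What remains is $\mathsf{Bernoulli}(p_c)$ percolation on a multigraph with at most $Cn^d$ edges, in which $a\ne b$ and $\P(\Flow\le j)\ge1/2$. The second part of Theorem~\ref{t.rbk} then gives
\begin{equation}\label{e.one}
\P(S_\ell\nlra S_{2n}\mid\cR)\ge n^{-\eps'}
\end{equation}
for large $\ell$.

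To improve the failure probability, put $\ell_0=\ell$ and $\ell_{i+1}=4\ell_i^{1+\eps'}$. Apply \eqref{e.one} with $\ell_i$ in place of $\ell$, for $0\le i<I:=\lceil4A/c_1\rceil$. The hypothesis on $s$ holds at each of these scales. The annuli are disjoint, so the probability that \eqref{e.one} fails in all of them is at most $\ell^{-A}$ for large $\ell$. Since $I$ does not depend on $\eps'$, we can take $\eps'$ so small that $\ell_I\le\ell^{1+\eps}$ and $\ell_I^{\eps'}\le\ell^\eps$. The proposition follows, and with it Theorems~\ref{t.main}, \ref{t.local} and~\ref{t.corr}.
\end{proof}

\end{document}
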